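\documentclass[reqno]{amsart}
\usepackage[a4paper,hmargin=2.45cm,height=9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\defect}{\mathscr D}
\newcommand{\rem}{\mathscr R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Lamellae for the diffuse-interface Ohta--Kawasaki energy]
{Global minimality of lamellae for the diffuse-interface
Ohta--Kawasaki energy at all parameters}
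\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ground states of the diffuse-interface Ohta--Kawasaki
energy with quartic double well at symmetric composition, for every
interface width, every strength of the Coulomb term, and every dimension.
Whenever the uniform state is unstable, a unique one-dimensional periodic
profile has the lowest energy density. On periodic and Neumann boxes
compatible with its period, the global minimizers are exactly the lamellae
with this profile. On arbitrary large boxes, minimizers are locally close
to these lamellae outside a vanishing fraction of the volume. The proof is
a dimension-independent calibration, which couples a Hamilton--Jacobi
subsolution, cubic in the order parameter, with a weighted Bochner identity
for the Coulomb field.
\end{abstract}

\maketitle

\subsection*{AI usage statement}
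\noindent This paper, including its proofs, was produced by an AI system.
The proofs do not rely on machine computation.

\section{Introduction}

A melt of diblock copolymers separates into domains of mesoscopic size,
because its two monomer species repel each other but are chemically
attached. When the two blocks have equal length, the observed domains are
flat alternating layers. Ohta and Kawasaki \cite{OK86} proposed to describe
the melt by the free energy
\begin{equation}\label{eq:OK}
 \int_\Omega\Bigl(\frac\varepsilon2|\nabla\mathsf u|^2
 +\frac{(1-\mathsf u^2)^2}{4\varepsilon}\Bigr)\dd x
 +\gamma\bigl\langle\mathsf u-m,(-\Delta)^{-1}(\mathsf u-m)\bigr\rangle,
 \qquad\fint_\Omega\mathsf u=m .
\end{equation}
Here $\varepsilon>0$ is the interface width and $\gamma>0$ is the strength
of the long-range term. Minimizers on large boxes are widely expected to be
constant or periodic (see, e.g., \cite{KMN20}). Computed phase diagrams
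\cite{CPW09,CMW11} indicate that for $m=0$ they are lamellar throughout the
ordered regime. The purpose of this paper is to prove this for all
$\varepsilon$ and $\gamma$.

\subsection{Overview of the literature}
In one dimension, periodicity of minimizers for small $\varepsilon$ goes
back to M\"uller \cite{Mu93}; see also \cite{RW03,CO05}. Giuliani,
Lebowitz, and Lieb \cite{GLL09} used reflection positivity to treat
one-dimensional diffuse energies with summable kernels and no small
parameter.

In higher dimensions, the energy of minimizers is known to be
equidistributed \cite{ACO09,Spa09}, and many periodic critical points of
\eqref{eq:OK} have been constructed and compared with computer assistance
\cite{BW19}. Exact one-dimensionality of diffuse minimizers was obtained by
Daneri, Kerschbaum, and Runa \cite{DKR22,DR21} for a different energy,
which is anisotropic and has an integrable kernel, in a perturbative range
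of parameters.

For isotropic sharp-interface energies, lamellae were shown to be globally
minimizing for weak interaction \cite{ST11}, in thin domains \cite{MS14},
and for rapidly decaying kernels near the critical surface tension
\cite{DR24}. The closest work to ours is the recent paper of Reggiani
\cite{Reg26}. It proves global minimality of lamellae on compatible boxes
for the sharp-interface limit of \eqref{eq:OK}, and for its screened
version, when $m=0$ and $2\le d\le7$. That proof converts two-point
correlations into $L^1$ norms of differences, which is possible because the
order parameter takes only the values $\pm1$. It therefore does not apply
to \eqref{eq:OK} for any $\varepsilon>0$.

\subsection{Overview of the results and proof strategy}
We prove that the optimal one-dimensional energy density is a lower bound
for \eqref{eq:OK} with $m=0$, for all $\varepsilon$, $\gamma$, and $d$, and
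we classify the equality cases (Theorems~\ref{thm:per}
and~\ref{thm:neu}). We also describe minimizers on large boxes of arbitrary
side (Theorem~\ref{thm:large}). Nothing is assumed small, so the results
include intermediate segregation, where the profile is close neither to a
sinusoid nor to a square wave. Asymmetric compositions and screened
interactions are not considered.

From \cite{Reg26} we take the general plan: an exact identity with
nonnegative defect, rigidity when the defect vanishes, and reflection for
Neumann conditions. Our certificate, however, is local and nonlinear. It is
a null Lagrangian in the order parameter and the Coulomb field. Its
second-order part is a weighted form of the Bochner--Reilly identity
\cite{Rei77}. Related identities occur in the theory of folds \cite{JK00},
in potential theory \cite{AM20}, and in the solution of the liquid drop
problem \cite{CG26}. Calibrations by null Lagrangians have also been used
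recently for skyrmions \cite{DMSS26}, where they are verified by ODE
analysis, and for Wigner crystals \cite{MuS26}.

The optimal profile is not explicit. Most of the work consists in proving
enough inequalities for it, uniformly in the parameters. We isolate eight
inequalities which hold near the onset of instability and cannot degenerate
as the parameters vary.

\section{Notations and preliminaries}

We write $\T_L^d:=\R^d/(L\Z)^d$ and $x_\pm:=\max\{\pm x,0\}$, and $\fint$
denotes an average. Functions on a torus are regarded as periodic functions
on $\R^d$. For matrices, $M:M':=\sum M_{ij}M'_{ij}$ and $|M|^2:=M:M$.

We shall compose Sobolev functions with locally Lipschitz, piecewise $C^1$
functions of two variables, whose derivatives jump only across finitely
many coordinate lines. The gradient of a Sobolev function vanishes almost
everywhere on each of its level sets. Hence the chain rule holds with
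either one-sided derivative on these lines. We always use the one from the
side of the origin.

\section{Main results}

\subsection{The functional and the admissible class}
Let $m=0$, $\mu:=(2\gamma\varepsilon^3)^{-1/2}$, and
$u(x):=\sqrt\mu\,\mathsf u(\varepsilon\sqrt\mu\,x)$. Up to a positive
factor and an additive constant, \eqref{eq:OK} becomes
\begin{equation}\label{eq:energy}
 \E_\mu(u;\Omega):=\int_\Omega e\dd x,\qquad
 e:=\frac12|\nabla u|^2+W(u)+\frac12|b|^2,\qquad
 W(u):=\frac{u^4}4-\frac{\mu u^2}2 .
\end{equation}
Here $\Omega=\T_L^d$ or $\Omega=(0,L)^d$, and $b:=\nabla\Delta^{-1}u$ is
computed with periodic or zero-flux conditions, respectively. The
admissible class is
$\mathcal A(\Omega):=\{u\in H^1(\Omega)\cap L^4(\Omega):\int_\Omega u=0\}$.

Since $\int u^2=-\int b\cdot\nabla u$, the only minimizer for $\mu\le2$ is
$u=0$. For $\mu>2$ we consider the cell problem
\begin{equation}\label{eq:cell}
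 \sigma(\mu):=\inf\Bigl\{\fint_0^\ell\Bigl(\frac{U_x^2}2+W(U)
 +\frac{V^2}2\Bigr):\ \ell>0,\ 0\le U\in H^1(0,\ell),\ U(\ell)=0,\
 V(x)=\int_0^xU\Bigr\}.
\end{equation}
A minimizer $U$ is always extended to $\R$ so as to be even about $0$ and
odd about $\ell$.

\subsection{Periodic and Neumann minimizers}

\begin{theorem}[Periodic boxes]\label{thm:per}
Let $\mu>2$. Problem \eqref{eq:cell} has a unique minimizer
$(\ell,U_\mu)$; set $h_*:=2\ell$. For all $d\ge1$, $L>0$, and
$u\in\mathcal A(\T_L^d)$,
\[
 \E_\mu(u;\T_L^d)\ge\sigma(\mu)L^d .
\]
Equality holds if and only if
\begin{equation}\label{eq:lamella}
 u(x)=U_\mu(x\cdot\nu+\varphi),\qquad|\nu|=1,\quad\varphi\in\R,
\end{equation}
with $L\nu\in2h_*\Z^d$. If such a $\nu$ exists, these are precisely the
global minimizers.
\end{theorem}

\begin{theorem}[Neumann boxes]\label{thm:neu}
Let $\mu>2$, $d\ge1$, and $L>0$. Every $u\in\mathcal A((0,L)^d)$ satisfies
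$\E_\mu(u;(0,L)^d)\ge\sigma(\mu)L^d$. Equality holds if and only if $L/h_*$
is an integer and $u(x)=\pm U_\mu(x_i)$ for some $i$.
\end{theorem}

\begin{theorem}[Arbitrary large boxes]\label{thm:large}
Let $\mu>2$ and $d\ge1$. For either boundary condition,
$L^{-d}\inf\E_\mu=\sigma(\mu)+O(L^{-2})$ as $L\to\infty$. Suppose that
$L^{-d}\E_\mu(u_L)\to\sigma(\mu)$, and extend $u_L$ by even reflection in
the Neumann case. Then, for all $\varrho,\vartheta>0$, the volume fraction
of points $x_0$ such that
\[
 \int_{|x-x_0|<\varrho}|u_L-u|^2\dd x\ge\vartheta
 \quad\text{for every $u$ of the form \eqref{eq:lamella}}
\]
tends to zero.
\end{theorem}

\subsection{Ideas of the proof}\label{sec:ideas}
Write $r:=|b|$, $n:=b/r$, and $M:=\nabla b$. Given two functions $F(r,u)$
and $G(r,u)$ that vanish at $r=0$, we set
\begin{equation}\label{eq:X}
 \mathbf X:=Fn-G\,(uI-M)n,\qquad \defect:=e-\sigma+\dv\mathbf X .
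\end{equation}
On a torus $\int\defect$ is the energy excess, so we want $\defect\ge0$.
Let $t:=u-n\cdot Mn$, which is $r$ times the mean curvature of the
equipotential surfaces. We shall see that, up to squares, $\defect$ equals
\begin{equation}\label{eq:rem}
 \rem(r,u,t):=H+Kt+\Bigl(G_r-\frac12G_u^2\Bigr)t^2,
\end{equation}
where, with $\Gamma:=rG$,
\begin{equation}\label{eq:HK}
 H:=W(u)+\frac{r^2}2-\sigma+uF_r-\frac12F_u^2,\qquad
 rK:=F-rF_r-u\Gamma_r+F_u\Gamma_u .
\end{equation}
The dimension does not appear in these expressions.

The condition $H\ge0$ is the Hamilton--Jacobi inequality of the
one-dimensional problem. We take $F$ odd and cubic in $u$. Its two
coefficients are then determined by the optimal profile, and $H$
automatically has the form $c(r)(u^2-y(r))^2$. Curved interfaces can gain
energy through the term $Kt$. The part of $G$ independent of $u$ cancels
$K$ along the optimal profile, and a part quadratic in $u$ makes $K$ small
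enough elsewhere. For large $r$ or $|u|$, we continue $F$ affinely in $r$
and truncate in $u$.

\section{Optimization of one-dimensional periodic stripes}\label{sec:1D}

\subsection{The cell problem}

\begin{lemma}\label{lem:cell}
For $\mu>2$, problem \eqref{eq:cell} has a minimizer, and $\sigma<0$. Every
minimizer is smooth, with $0<U\le\sqrt\mu$ on $[0,\ell)$ and
$U_x(\ell)<0$. With $Z(x):=\int_x^\ell V$, it satisfies
\begin{equation}\label{eq:EL}
 U_{xx}=W'(U)+Z,\qquad \int_0^\ell(ZU-U_x^2)=0,\qquad
 W(U)+\frac{V^2}2+ZU-\frac{U_x^2}2=\sigma .
\end{equation}
If $\mu_i\to\mu>2$, minimizers for $\mu_i$ subconverge in
$C^\infty_{\rm loc}$ to a minimizer for $\mu$. As $\mu\downarrow2$, we have
$U,V\to0$, $-U_x/V\to1$, and $Z/U\to1$ uniformly.
\end{lemma}

\begin{proof}
Multiples of $\cos x$ give $\sigma\le-(\mu-2)^2/6$. The energy in
\eqref{eq:cell} equals
\[
 \fint_0^\ell\Bigl(\frac12(U_x+V)^2+\frac14U^4-\frac{\mu-2}2U^2\Bigr).
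\]
Let $(\tilde U,\tilde V):=(U,V)/\sqrt{\mu-2}$. A competitor with energy at
most $-(\mu-2)^2/7$ satisfies
\[
 \fint\tilde U^2\ge\frac27,\quad\fint\tilde U^4\le4,\quad
 \fint(\tilde U_x^2+\tilde V^2)\le2\mu,\quad
 \fint(\tilde U_x+\tilde V)^2\le2(\mu-2).
\]
Poincar\'e's inequality bounds $\ell$ from below. By H\"older's inequality
and $U\ge0$, the ratio $\tilde V/\ell$ is bounded below on a fixed fraction
of $(0,\ell)$, and this bounds $\ell$ from above. Both bounds are uniform
for bounded $\mu$. The direct method gives a minimizer.

Suppose $U(x_1)=0$ with $0<x_1<\ell$. The restrictions of $U$ to $(0,x_1)$
and $(x_1,\ell)$ are competitors, the second with field $V-V(x_1)\le V$.
Hence both are minimizers and $V(x_1)=0$. The first is then identically
zero, contradicting $\sigma<0$. Thus the Euler--Lagrange equation holds in
$(0,\ell)$. Variations at $0$ give $U_x(0)=0$; one-sided variations suffice
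if $U(0)=0$. Dilations give $\int U_x^2=\int V^2=\int ZU$. The left side of
the last equation in \eqref{eq:EL} is constant, and averaging identifies
its value. At a zero of $U$ it yields $U_x^2=V^2-2\sigma>0$, so $U(0)>0$
and $U_x(\ell)<0$. At a maximum of $U$ we have $W'(U)\le-Z\le0$, so
$U\le\sqrt\mu$.

Compactness follows from the uniform bounds, the equation, and the
continuity of the concave function $\sigma$. As $\mu\downarrow2$, every
limit of $\tilde U$ is a positive multiple of $\cos x$, with $\ell=\pi/2$,
and the convergence is smooth.
\end{proof}

\subsection{The field as independent variable}
Fix a minimizer. We use $r=V(x)\in[0,R]$, where $R:=V(\ell)$, as a
coordinate on $[0,\ell]$, and write
\[
 X':=\frac{\mathrm dX}{\mathrm dr},\qquad
 \dot X:=\frac{X'}r=\frac{X_x}{UV},\qquad \LL_iX:=r^2\dot X+iX .
\]
The dot preserves the class of smooth functions of $x$ that are even about
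both $0$ and $\ell$. These are smooth functions of $r^2\in[0,R^2]$. By
\eqref{eq:EL}, $\Phi(x):=\int_0^x(ZU-U_x^2)$ is odd about both points.
Hence the class contains
\[
 y:=U^2,\qquad Q:=-\frac{U_x}V,\qquad w:=\frac ZU,\qquad
 f:=\frac\Phi{UV}.
\]
Note that $w>0$ and $Q(R)>0$. Since $f(0)=w(0)$ and $f(R)=Q(R)$, the class
also contains the functions $k$ and $B$ defined by
\begin{equation}\label{eq:f}
 f=w+r^2k=Q+\tfrac23yB .
\end{equation}
We further set
\begin{gather*}
 q:=rQ,\qquad\beta:=rB,\qquad\chi:=\tfrac14-\tfrac12\beta^2,\qquad
 c:=\chi-\tfrac13\beta',\\
 P:=\dot Q,\qquad\eta:=-\dot w,\qquad\zeta:=-\dot\eta,\qquad A:=-\dot B,
 \qquad\psi:=\eta+\tfrac23QB,\qquad S:=2PB-\dot P-\dot k .
\end{gather*}
The equations for $U$, $Z$, and $\Phi$ become
\begin{equation}\label{eq:basic}
 \dot y=-2Q,\qquad q'=Q+r^2P=\mu-y-w,\qquad y\eta=1-Qw,\qquad
 \dot f=\tfrac23QB-k .
\end{equation}
Differentiating \eqref{eq:basic} and \eqref{eq:f} gives
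\begin{align}
 \LL_3P&=2Q+\eta,&\LL_5\dot P&=2P-\zeta,\label{eq:P}\\
 y\zeta&=Pw-3Q\eta,&y\dot\zeta&=5Q\zeta-4P\eta+\dot Pw,\label{eq:zeta}\\
 \LL_3k&=\psi,&\LL_5\dot k&=\dot\psi=\tfrac23(PB-QA)-\zeta,\label{eq:k}\\
 \tfrac23yA&=P+k-2QB,&y\dot A&=5QA-\tfrac32S.\label{eq:A}
\end{align}
Likewise, $(rf)'=w+\frac23q\beta$ gives $\frac23y\beta'=w-q'+2q\beta$.
Since $q''=2q-w'$, it follows that
\begin{align}
 y\beta''&=-q(12c-\beta')-2y\beta\beta'+3(\beta w+w'),\label{eq:b2}\\
 y\beta'''&=7q\beta''+(8q'+2y)\beta'-3(w+\beta w'-w'').\label{eq:b3}
\end{align}
We shall integrate these equations from either endpoint:
\begin{align}
 \LL_iX=Y\quad&\Longrightarrow\quad(r^iX)'=r^{i-1}Y,\label{eq:fwd}\\
 y\dot X=iQX-Y\quad&\Longrightarrow\quad
 (y^{i/2}X)'=-r\,y^{i/2-1}Y.\label{eq:bwd}
\end{align}
In the first case $X(r)$ is a weighted average of $Y/i$ over $[0,r]$. In
the second, if $Q>0$ on $[r,R]$, it is a weighted average of $Y/(iQ)$ over
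$[r,R]$.

\begin{definition}
A minimizer of \eqref{eq:cell} is \emph{regular} if the eight functions
\begin{equation}\label{eq:eight}
 P,\quad\zeta,\quad A,\quad\beta',\quad2\eta B-\zeta,\quad
 \psi-\tfrac{12}5k,\quad3kB-QA,\quad f(12c-\beta')-Bw
\end{equation}
are positive on $[0,R]$. It is \emph{weakly regular} if they are
nonnegative.
\end{definition}

These functions converge uniformly along the convergent sequences of
Lemma~\ref{lem:cell}, because they are formed by differentiation and by
division by functions with simple zeros.

\begin{lemma}\label{lem:onset}
For $\mu$ close to $2$, every minimizer is regular.
\end{lemma}

\begin{proof}
As $\mu\downarrow2$ we have $R\to0$ and $Q,w\to1$ uniformly. Consider
successively the pairs $(P,\eta)$, $(k,B)$, $(\dot P,\zeta)$, and
$(\dot k,A)$. By \eqref{eq:fwd} and \eqref{eq:bwd}, equations
\eqref{eq:P}--\eqref{eq:A} express each member of a pair as an average of
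an affine function of the other. The slopes are at most $\frac12+o(1)$ in
absolute value, and the constant terms involve only earlier pairs. Each
pair therefore converges uniformly to the solution of the corresponding
system with constant coefficients:
\[
 (P,\eta)\to(\tfrac34,\tfrac14),\quad(k,B)\to(\tfrac3{16},\tfrac{15}{32}),
 \quad(\dot P,\zeta)\to(\tfrac9{32},\tfrac3{32}),\quad
 (\dot k,A)\to(\tfrac3{256},\tfrac{63}{512}).
\]
The functions \eqref{eq:eight} thus tend to $\frac34$, $\frac3{32}$,
$\frac{63}{512}$, $\frac{15}{32}$, $\frac9{64}$, $\frac9{80}$,
$\frac9{64}$, and $\frac3{16}$.
\end{proof}

\subsection{Consequences of weak regularity}
For the rest of this section the minimizer is weakly regular.

By \eqref{eq:zeta}, \eqref{eq:A}, and \eqref{eq:bwd},
\begin{equation}\label{eq:int}
 y^{3/2}\eta=\int_r^Ry^{1/2}Pw\,r\dd r,\qquad
 y^{3/2}B=\frac32\int_r^Ry^{1/2}(P+k)\,r\dd r .
\end{equation}
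Thus $\eta\ge0$, and \eqref{eq:P} gives $P>0$ where $Q>0$. Hence $\eta>0$
on $[0,R]$, and then $P>0$ wherever $Q\ge0$. The condition
$\psi\ge\frac{12}5k$ says that $r^{3/5}k$ is nondecreasing, so $k\ge0$ and
$f>0$. The function $B$ is nonincreasing, and it is positive at $R$ by
\eqref{eq:A}. We may therefore introduce the ratios
\begin{gather*}
 \rho:=r^2B,\qquad\xi:=\frac Qf,\qquad\tau:=\frac wf,\qquad
 a:=1-\tau=\frac{r^2k}f,\qquad j:=\frac{r^2\eta}f,\\
 \theta:=\frac{\beta'}B,\qquad v:=1-\theta=\frac{r^2A}B,\qquad
 \omega:=v-a=\tau-\theta,\qquad\kappa:=\frac cB,\qquad
 \Xi:=2\kappa-\frac\theta3=\frac{2\chi}B-\theta .
\end{gather*}
Then $\xi\le1$ and $a,v\in[0,1]$. Moreover $a$ is nondecreasing, since
$a/\tau=r^2k/w$. The last two conditions in \eqref{eq:eight} give
\begin{equation}\label{eq:last}
 \xi v\le3a,\qquad12\kappa\ge\theta+\tau,
 \quad\text{equivalently}\quad6\Xi\ge\omega .
\end{equation}
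In particular $c>0$. Evaluating at $r=0$ gives $3-4B(0)\ge2B(0)$. Hence
\begin{equation}\label{eq:half}
 \beta^2=\rho B<\tfrac12,\qquad B\le\tfrac12 .
\end{equation}

Next, $\LL_3(3k-BP)=(3-B)\eta+r^2AP\ge\frac52\eta$, and $\eta$ is
nonincreasing. This proves the first inequality below, and so $k>0$. The
second follows from \eqref{eq:int}, since $w$ decreases. The other two
follow from $\zeta\le2\eta B$, \eqref{eq:zeta}, and \eqref{eq:f}:
\begin{equation}\label{eq:four}
 3k\ge BP+\tfrac56\eta,\qquad\eta<\tfrac23wB,\qquad P\tau\le3\eta,\qquad
 \zeta\le\tfrac23PB\tau\ \text{ if }Q\ge0 .
\end{equation}
Together with $\psi\ge\frac{12}5k$, they give
\begin{equation}\label{eq:ja}
 j\le\tfrac{18}5a,\qquad j\le\tfrac23\rho\tau,\qquad
 a\le\tfrac5{18}\rho(\tau+\xi)\le\tfrac59\rho .
\end{equation}
Finally, the first equation in \eqref{eq:A} reads
\begin{equation}\label{eq:omega}
 \omega=\frac{r^2P}f-2\rho\xi+\xi v,\qquad\text{that is,}\qquad
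 \frac{q'-2q\beta}f=\omega+\xi\theta .
\end{equation}

The profile $U$ need not be monotone on $[0,\ell]$, so $Q$ may change sign.
We write $\{Q\ge0\}=[r_0,R]$.

\begin{lemma}\label{lem:sides}
On $\{Q\le0\}$ we have
\begin{equation}\label{eq:bulk}
\begin{gathered}
 r^2\zeta\le\tfrac23\rho P+\tfrac23|Q|,\qquad3P+\tfrac{16}9|Q|\le\eta,
 \qquad P\le k,\\
 |\xi|\le\tfrac38B\tau\le\tfrac3{16},\qquad0\le\omega\le\min\{3a,\rho\}.
\end{gathered}
\end{equation}
On $\{Q\ge0\}$ we have $\dot P\ge0$, $P^2>Q\dot P$, and $Pk>Q\dot k$.
\end{lemma}

\begin{proof}
Let $Q\le0$. By \eqref{eq:f}, $w+|Q|\le\frac23yB$. Hence
$r^2\eta\le\frac23\rho w\le\frac29y$, and \eqref{eq:zeta} gives the first
bound. Consequently
\[
 \bigl(r^5\dot P-\tfrac29r^3Q\bigr)'
 =r^4\bigl(\tfrac{16}9P-\zeta\bigr)+\tfrac23r^2|Q|\ge0 .
\]
Thus $r^2\dot P\ge\frac29Q$, which is the second bound by \eqref{eq:P}. The
third follows from $\LL_3(k-P)=2|Q|(1-B/3)$, and the fourth from the second
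and \eqref{eq:four}. By \eqref{eq:omega},
\[
 (1-\xi)\omega=\frac{r^2P}f+|\xi|(2\rho-a)\ge0,\qquad
 \omega\le\frac{r^2(P+|Q|)}f\le\frac9{16}j .
\]
Now \eqref{eq:ja} gives the last bound.

On $[r_0,R]$, equations \eqref{eq:P}, \eqref{eq:k} and the bounds
\eqref{eq:four} give $\LL_5\dot P>0$ and
\begin{align*}
 \LL_5(P^2-Q\dot P)&=P(\eta+2P)+Q\zeta>0,\\
 \LL_5(Pk-Q\dot k)&=2Q\bigl(k-\tfrac13BP\bigr)+k(\eta+2P)+Q\zeta
 +\tfrac23Q^2A>0 .
\end{align*}
We integrate from $r_0$ using \eqref{eq:fwd}. If $r_0>0$, then $Q(r_0)=0$,
and the three inequalities hold at $r_0$ by the first part.
\end{proof}

The next estimate is the main quantitative input for the calibration.

\begin{lemma}\label{lem:forward}
We have $\omega\le\frac14+\xi\Xi$ on $[0,R]$, and $\omega\le a+\xi\Xi$ on
$[r_0,R]$.
\end{lemma}

\begin{proof}
Let $N:=q'-2q\beta$ and $\Upsilon:=2\chi q-\beta N$. From $q''=2q+r\eta$ we
get $N'+2\beta N=r\eta+q(8\chi-2\beta')$, and hence
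\[
 \Upsilon'+2\beta\Upsilon=(2\chi-\beta')N-\beta r\eta .
\]
By \eqref{eq:omega}, $\Upsilon=\beta f(\xi\Xi-\omega)$. Let $\phi$ be
$\frac14$ or $a$, on the respective interval, and let
$J:=\phi+\xi\Xi-\omega$. Since $r^2\dot f/f=\frac23\rho\xi-a$,
\begin{equation}\label{eq:J}
 \frac{(\beta fJ)'+2\beta^2fJ}{Bf}
 =\Xi(\omega+\xi\theta)-j
 +\phi\bigl(\theta-a+2\rho+\tfrac23\rho\xi\bigr)+r\phi' .
\end{equation}

Consider a point where $J<0$. If $\xi\ge0$, then $6\Xi\ge\omega$ forces
$\omega>0$, so $\Xi>0$ and $\omega>\phi$. If $\xi<0$, then
$\omega+\xi\theta>\frac14-|\xi|/(2B)>0$ by \eqref{eq:bulk}, so again
$\Xi>0$. In both cases
\[
 \Xi(\omega+\xi\theta)\ge\phi\,\xi\Xi=\phi(J+\omega-\phi).
\]
The right side of \eqref{eq:J} is therefore at least $\phi J+E$, where
\[
 E:=\phi\bigl(\tau-\phi-a+2\rho+\tfrac23\rho\xi\bigr)+r\phi'-j .
\]

We claim that $E\ge0$. If $\phi=a$, then
$ra'=j+\tau(\frac23\rho\xi-a)$, so $E=2a(\rho-a)+\frac23\rho\xi\ge0$. If
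$\phi=\frac14$, then $\frac23\rho\xi\ge-\tau/8$ by \eqref{eq:bulk} and
\eqref{eq:half}, so $4E\ge\frac58(1-3a)+2\rho-4j$. By \eqref{eq:ja},
\[
 2\rho-4j\ge-\frac{18a(1-4a)}{5\tau}\quad(a\le\tfrac14),\qquad
 2\rho-4j\ge\frac65a(4a-1)\quad(a\ge\tfrac14).
\]
These give, respectively,
\[
 4\tau E\ge0.625-6.1a+16.275a^2,\qquad4E\ge0.625-3.075a+4.8a^2 .
\]
Both quadratics have negative discriminant, which proves the claim.

Thus $(\beta fJ)'\ge(\phi/r-2\beta)\beta fJ$ wherever $J<0$. For
$\phi=\frac14$ we have $J(0)\ge\frac14-\frac3{16}>0$. For $\phi=a$, the
coefficient $a/r$ is bounded and $J(r_0)\ge0$. Indeed,
$J(r_0)=r_0^2(k-P)/f$ if $r_0>0$, and $J(0)=\xi\Xi\ge0$ if $r_0=0$.
Gronwall's inequality gives $J\ge0$ in both cases.
\end{proof}

\begin{proposition}\label{prop:strict}
A weakly regular minimizer is regular.
\end{proposition}

\begin{proof}
A nonnegative smooth function $X$ on $[0,R]$ cannot have a zero at which
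$y\dot X<0$, since it would be negative to the right. It cannot have a zero
at which $r^2\dot X>0$, since it would be negative to the left. We exclude
zeros of each function in \eqref{eq:eight}, using Lemma~\ref{lem:sides}
throughout.

\step{Step 1: $\zeta$, $P$, and $A$.}
At a zero of $\zeta$ we have $Pw=3Q\eta$. Hence $Q\ge0$, so $P>0$ and
$Q>0$. Then $y\dot\zeta=-(w/Q)(\frac43P^2-Q\dot P)<0$.

A zero of $P$ has $Q<0$, so $r<R$. Being a minimum, it satisfies
$\LL_5\dot P\ge0$. This contradicts $\LL_5\dot P=-\zeta<0$.

At a zero of $A$ we have $2QB=P+k$, so $Q>0$ and
$QS=(P^2-Q\dot P)+(Pk-Q\dot k)>0$. Hence $y\dot A<0$.

\step{Step 2: $X=2\eta B-\zeta$.}
If $Q\le0$, then $y\zeta<3\eta(w+|Q|)\le2y\eta B$. At a zero with $Q>0$,
equations \eqref{eq:zeta} and \eqref{eq:A} give
\[
 y\dot X=2QB\eta-2BPw-3\eta(P+k)+4P\eta-\dot Pw<0,
\]
because $2QB\le P+k$, $2Bw\ge3\eta$, and $\dot P\ge0$.

\step{Step 3: $\beta'$.}
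We have $\beta'(0)=B(0)>0$, and
\[
 w+\beta w'-w''=w-\rho\eta+\eta-r^2\zeta\ge w(1-2\beta^2)+\eta>0 .
\]
At an interior zero, $\beta''=0$ and \eqref{eq:b3} gives $\beta'''<0$. At a
zero at $R$, it gives $\beta''>0$. Both contradict $\beta'\ge0$.

\step{Step 4: $X=\psi-\frac{12}5k$.}
At a zero, \eqref{eq:k} gives
\[
 r^2\dot X=\tfrac35\psi+\tfrac23\rho P-\tfrac23r^2QA-r^2\zeta .
\]
If $Q\le0$, this is at least
$\frac35(\eta-\frac13|Q|)-\frac23|Q|$, which is positive since
$|Q|\le\frac9{16}\eta$. If $Q>0$, it is at least
$\frac35\psi+\frac23\rho Pa-\frac23r^2QA$ by \eqref{eq:four}. For
$\rho\le\frac14$ this is positive, because
$\frac23r^2QA\le2\rho k\le k/2$. For $\rho\ge\frac14$ we use
$\frac35\psi>\frac12\psi+\frac16k$ and $3\eta\ge P\tau$ to obtain
\[
 \tfrac35\psi+\tfrac23\rho Pa>\tfrac13QB+\tfrac16(P+k)
 \ge\tfrac23QB\ge\tfrac23r^2QA .
\]

\step{Step 5: $X=3kB-QA$.}
A zero has $Q>0$ and $3a=\xi v\le1$. We claim that $Y:=10kB-S$ is positive
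on the initial interval $\{a\le\frac13\}$. By \eqref{eq:P} and
\eqref{eq:k},
\[
 \frac{\LL_5Y+2\rho Y}B=12\psi+k(4+10\theta+20\rho)-\frac{2\zeta}B
 -\frac{2QA}{3B}-P\Bigl(\frac{22}3+2\theta+4\rho-\frac2B\Bigr).
\]
By weak regularity, the first four terms sum to at least
$k(30+10\theta+20\rho)-4\eta$. We insert
$k\ge\frac13BP+\frac5{18}\eta$, and then $\eta\ge\frac29P$. Since
$0\le\theta\le1$ and $\rho=\beta^2/B$, the right side is at least
\[
 P\Bigl(10B+\frac{2-2.8\beta^2}B+\frac{20}3\beta^2-7.8\Bigr).
\]
The bracket is affine in $\beta^2\in[0,\frac12]$. At the two endpoints it
is at least $2\sqrt{20}-7.8>0$ and $2\sqrt6+\frac{10}3-7.8>0$. Integration
from $r=0$ proves the claim.

At a zero of $X$ we now get $y\dot A=\frac32Y>0$ from \eqref{eq:A}. Since
$X/Q=3Bk/Q-A$ and $Bk/Q$ is nonincreasing, $y\dot X<0$.

\step{Step 6: $X=12c-\beta'-B\tau$.}
Let $X_0:=12c-\beta'$. By \eqref{eq:b2}, \eqref{eq:basic}, and
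$yB=\frac32(1-\xi)f$,
\begin{align*}
 y\dot X_0&=5QX_0-3(1-\xi)Bw\,\theta/\tau-15(Bw-\eta),\\
 -y\,(B\tau)^{\boldsymbol\cdot}&=\frac32(1-\xi)Bw
 \Bigl(\frac\omega\rho+\frac\eta{wB}+\frac23\xi\Bigr),
\end{align*}
where $\omega/\rho$ is extended continuously to $r=0$. Since
$\eta<\frac23wB$, at a zero of $X$ we have
\[
 y\dot X<\frac32(1-\xi)Bw\Bigl(\frac\omega\rho-2-\frac{2\theta}\tau\Bigr).
\]
It remains to see that the last bracket is nonpositive. Suppose $r>0$. If
$Q\le0$, then $\omega\le\rho$. If $Q>0$, then $\Xi=\omega/6$ at the zero,
and Lemma~\ref{lem:forward} gives $\omega\le\frac65a\le\rho$. At $r=0$ we
have $\theta=\tau=1$, and it suffices that $\omega\le4\rho$ on $[0,R]$.
This holds by \eqref{eq:bulk} where $Q\le0$. Where $Q\ge0$,
\eqref{eq:omega} gives $\omega\le3j/\tau+3a\le\frac{11}3\rho$.
\end{proof}

We finish with the pointwise bounds used in the next section. Let
\[
 D_1:=\frac{(\mu-y)B}f,\qquad D:=\frac{\mu B}f=D_1+\frac32(1-\xi).
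\]

\begin{lemma}\label{lem:key}
On $[0,R]$ we have
\[
 \omega_+^2\le7a\kappa,\qquad0\le D_1\le\tfrac58(1+\xi),\qquad
 r^2k\le\tfrac5{18}\mu .
\]
If $Q\ge0$ and $a\le\frac38$, then also $\max\{a,v\}^2\le18a\kappa$.
\end{lemma}

\begin{proof}
Let $\phi:=\min\{a,\frac14\}$. If $\omega>0$ and $Q\ge0$, then $\Xi>0$.
Multiplying $\omega\le\phi+\xi\Xi$ by $v$ and using $\xi v\le3a$, we obtain
\begin{equation}\label{eq:prod}
 6a\kappa\ge\omega^2-\phi\omega+a(\tau-\phi)=v^2-(2a+\phi)v+a .
\end{equation}

For the first bound assume $\omega>0$. If $a\ge\frac{12}{19}$, then
$\omega^2\le\tau^2\le12\tau\kappa\le7a\kappa$. Let $a\le\frac{12}{19}$ and
$Q\ge0$. By \eqref{eq:prod} it suffices that
$\omega^2/7-\phi\omega+a(\tau-\phi)\ge0$. For $a\le\frac14$ this expression
is at least $a-\frac{15}4a^2\ge0$. For $a\ge\frac14$ it decreases in
$\omega\in[0,\tau]$, so it is at least $\tau^2/7-(a-\frac12)^2$. The latter
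is concave in $a$ and positive at $\frac14$ and $\frac{12}{19}$. If instead
$Q<0$, then $\omega\le\min\{3a,\frac14\}$ and $12\kappa\ge\frac74-2a$. The
bound follows from
\[
 12\omega^2\le\min\{9a,\tfrac34\}\le7a(\tfrac74-2a),
 \qquad0\le a\le\tfrac{12}{19}.
\]

For the last assertion, $a\le\frac38$ gives $a\le\tau\le12\kappa$. It also
gives $(2a+\phi)^2\le\frac83a$. Hence, if $v>a$, the right side of
\eqref{eq:prod} is at least $v^2/3$.

We have $D_1\ge0$ by Lemma~\ref{lem:cell}. If $Q<0$, then \eqref{eq:bulk}
gives $D_1=B(\tau+\xi+r^2P/f)\le\frac12\le\frac58(1+\xi)$. Let $Q\ge0$.
By \eqref{eq:basic}, \eqref{eq:omega}, and $2\beta^2=1-2B(\Xi+\theta)$,
\[
 D_1=\xi+B\bigl((1-\xi)\theta+2(\omega-\xi\Xi)\bigr).
\]
If $\omega>0$, then $\theta\le1-\phi$, so
$D_1\le\frac12(1+\xi)(1+\phi)$. If $\omega\le0$, then $\omega\le\xi\Xi$ by
\eqref{eq:last}, so $D_1\le\frac12(1+\xi)$.

Finally, by \eqref{eq:half} and \eqref{eq:ja},
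\[
 \frac\mu f=2\tau+2\rho\xi+(1-\xi)\Bigl(\frac3{2B}-\theta\Bigr)
 \ge2\rho\ge\frac{18}5\,\frac{r^2k}f .\qedhere
\]
\end{proof}

\section{Construction of the calibration}\label{sec:calibration}

\begin{proposition}\label{prop:calibration}
Let $U$ be a regular minimizer of \eqref{eq:cell}. There are locally
Lipschitz, piecewise $C^1$ functions $F,G$ on $[0,\infty)\times\R$ with the
following properties.
\begin{enumerate}
\item They vanish at $r=0$, and $F_r$, $F_u/r$, $G_r$, $G_u$ are bounded.
\item For $r>0$ we have $G>0$, $G_r>\frac12G_u^2$, and $\rem\ge0$.
\item If $r>0$ and $\rem(r,u,t)=0$, then $t=0$, $r\le R$, $u^2=y(r)$, and
$F_u=q(r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $F$ odd and $G=\Gamma/r$ even in $u$. In Steps 1--3 we assume
$s:=u^2\le\mu$. Note that
\[
 r^2\bigl(G_r-\tfrac12G_u^2\bigr)=r\Gamma_r-\Gamma-\tfrac12\Gamma_u^2 .
\]

\step{Step 1: definition for $r\le R$.}
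Let
\[
 F:=(q+\beta y)u-\tfrac13\beta u^3 .
\]
Along the curve $(r,u)=(V(x),U(x))$ we have $F=\Phi$ and $F_u=q=-U_x$.
Differentiating the first identity gives $F_r=Z$. By \eqref{eq:EL}, $H=0$
on this curve, and
\[
 H_u=W'(U)+Z+\frac{\mathrm d}{\mathrm dx}F_u(V,U)=0 .
\]
Since $H$ is an even quartic in $u$ with leading coefficient $c$,
\begin{equation}\label{eq:H}
 H=c\,(s-y)^2 .
\end{equation}
With $\delta:=r^3k=rfa$, the values of $F$ and $F_r$ on the curve also give
\begin{equation}\label{eq:Fr}
 F_r=u\bigl(w-\tfrac13\beta'(s-y)\bigr),\qquad
 F-rF_r=u\bigl(\delta-\tfrac13\beta v(s-y)\bigr).
\end{equation}
We define
\[
 \Gamma:=\int_0^r\delta+g(r)(y-s),\qquad
 g'+2\beta g=\tfrac13\beta\min\{a,v\},\quad g(0)=0 .
\]
Then \eqref{eq:HK} gives $rK=-\frac13\beta\omega_+u(s-y)$. By
Lemma~\ref{lem:key},
\begin{equation}\label{eq:disc}
 (rK)^2=4H\,\frac{s\rho\,\omega_+^2}{36\kappa}
 \le4H\,r\delta\,\frac7{36}\,\frac{sB}f .
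\end{equation}
Since $\delta/r^{12/5}$, $a$, and $\beta$ are nondecreasing,
\begin{equation}\label{eq:lambda}
 \int_0^r\delta\le\frac5{17}r\delta,\qquad
 0\le\lambda:=\frac{6g}a\le1-\mathrm e^{-2\rho}.
\end{equation}

\step{Step 2: positivity for $0<r\le R$.}
Let $\Theta(s):=(r\Gamma_r-\Gamma-2g^2s)/(r\delta)$. We prove that
\begin{equation}\label{eq:goal}
 \Theta(0)>0,\qquad
 \Theta(\mu)>\frac7{36}D
 +\frac1{12}\Bigl(\frac{\Gamma_r}\delta\Bigr)^2\Big|_{s=\mu}.
\end{equation}
As $\Theta$ is affine, \eqref{eq:H}, \eqref{eq:disc}, and \eqref{eq:goal}
show that $\rem$ is a positive definite quadratic form in $(s-y,t)$. This
gives (2) and (3) in the present region, apart from $G>0$. The last term in
\eqref{eq:goal} is reserved for Step 4.

With $\lambda_0:=\min\{1,v/a\}$, we have
\[
 \frac{\Gamma_r}\delta
 =1-\frac{\lambda\xi}3-\frac{\lambda_0-\lambda}3\,\frac Bf(s-y),\qquad
 \Theta(s)\ge\frac{\Gamma_r}\delta-\frac5{17}
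 +\frac\lambda{6\rho}\,\frac Bf(s-y-2gs).
\]
At $s=0$ this gives
\[
 \Theta(0)\ge\frac{12}{17}-\frac{\lambda\xi}3
 -\frac{1-\xi}2\Bigl(\lambda\Bigl(1+\frac1{2\rho}\Bigr)-\lambda_0\Bigr).
\]
The function $(1-\mathrm e^{-x})(1+1/x)$ tends to $1$ at $0$ and $\infty$,
and equals $(1+x)^2/(1+x+x^2)\le\frac43$ at its critical points. Hence
$\lambda(1+\frac1{2\rho})\le\frac43$. If $\xi\ge0$, we get
$\Theta(0)\ge\frac{12}{17}-\frac23>0$. If $\xi<0$, then \eqref{eq:bulk}
gives $\lambda_0=1$ and $\Theta(0)\ge\frac{12}{17}-\frac{19}{96}>0$.

At $s=\mu$, Lemma~\ref{lem:key}, \eqref{eq:ja}, and $g\le a/6$ give
\[
 \frac{19-5\xi}{24}\le\frac{\Gamma_r}\delta\le2,\qquad
 D\le\frac{17-7\xi}8,\qquad
 \frac\lambda{6\rho}(D_1-2gD)\ge-\frac{a(1-\xi)}{12\rho}
 \ge-\frac{5(1-\xi^2)}{216}.
\]
The function $x-x^2/12$ increases on $[0,2]$. The difference of the two
sides of the second inequality in \eqref{eq:goal} is therefore at least
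\begin{multline*}
 \frac{19-5\xi}{24}-\frac1{12}\Bigl(\frac{19-5\xi}{24}\Bigr)^2-\frac5{17}
 -\frac{5(1-\xi^2)}{216}-\frac{7(17-7\xi)}{288}\\
 \ge0.0089-0.0108|\xi|+0.0195\xi^2>0 .
\end{multline*}

\step{Step 3: the region $r>R$.}
In this step $\delta$ and all the functions of Section~\ref{sec:1D} are
evaluated at $R$. Thus $y=0$, $\xi=1$, $qw=R$, $\tau=w^2$, and $\delta=qa$.
Let
\[
 z:=r-R,\qquad\bar v:=\max\{a,v\},\qquad\beta_1:=B(1-\bar v),\qquad
 p:=\frac{s\beta}q,\qquad w_1:=w-\beta_1s .
\]
Then $0\le p\le D\le\frac54$, $\beta_1\le\beta'$, and
$q\beta_1\le\beta w$. Hence $0\le\beta_1s\le\frac54w$ and $w_1^2\le\tau$.
We set
\[
 F:=(q+wz)u-\tfrac13(\beta+\beta_1z)u^3 .
\]
Expanding \eqref{eq:HK} in $z$ gives
\begin{equation}\label{eq:Hext}
 H=\Bigl(c+\frac{\beta'-\beta_1}3\Bigr)s^2
 +zs\bigl(\beta w+(1-p)q\beta_1\bigr)+\frac{1-w_1^2}2z^2
 \ge cs^2+\frac a2z^2 .
\end{equation}
For a constant $a_1\in[6g(R),a]$ to be chosen, continue $g$ and
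$\Gamma=\Gamma_0(r)-g(r)s$ by
\[
 g'+2\beta g=\tfrac13\beta a_1,\qquad\Gamma_0'=\delta-2qg .
\]
Then $\lambda:=6g/a\in[0,1]$ and
$rK=-\frac13\beta(\bar v-a_1)us-2guw_1z$. By \eqref{eq:Hext} and the
Cauchy--Schwarz inequality,
\[
 \frac{(rK)^2}{4H}+\frac12\Gamma_u^2
 \le\frac{s\beta^2(\bar v-a_1)^2}{36c}+\frac{2g^2s}a
 \le R\delta\Bigl(\frac{p(\bar v-a_1)^2}{36a\kappa}
 +\frac{p\lambda}{18\rho}\Bigr).
\]
To obtain $\rem>0$ it is thus enough to prove
\begin{equation}\label{eq:goalext}
 \frac{r\Gamma_r-\Gamma}{R\delta}-\frac{p\lambda}{18\rho}
 -\frac5{72}\Bigl(\frac{\Gamma_r}\delta\Bigr)^2
 >\frac{p(\bar v-a_1)^2}{36a\kappa},
\end{equation}
where the third term is again reserved for Step 4.

If $a\le\frac38$, take $a_1:=6g(R)$. Then $g$ is constant and
$\Gamma_r=\delta(1-\lambda/3)$. By \eqref{eq:lambda}, the left side of
\eqref{eq:goalext} is at least $\frac{12}{17}-\frac\lambda3-\frac5{72}$.
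Since $\bar v-a_1=\lambda\omega_++(1-\lambda)\bar v$, convexity and
Lemma~\ref{lem:key} bound the right side by
$\frac5{144}(18-11\lambda)$. This is smaller for $\lambda=0$ and
$\lambda=1$, hence for all $\lambda\in[0,1]$.

If $a>\frac38$, take $a_1:=a$. The right side of \eqref{eq:goalext} is at
most $\frac7{36}p$, and $\rho\ge\frac45$ by \eqref{eq:ja}. From
$\Gamma_0'=\frac23\delta+(q/\beta)g'$ and \eqref{eq:lambda} we get
\[
 \frac{\Gamma_r}\delta=\frac23+\frac{(1-p)(1-\lambda)}3,\qquad
 \frac{r\Gamma_r-\Gamma}{R\delta}\ge\frac{19}{51}
 +(1-p)\frac{rg'-g}{\rho a}.
\]
Since $g$ is nondecreasing and concave on $[R,\infty)$,
\[
 -\tfrac16a\le rg'-g\le Rg'=\tfrac13\rho a(1-\lambda).
\]
For $p\le1$, inequality \eqref{eq:goalext} now follows from
\[
 \tfrac5{24}(1-p)+\tfrac5{72}p+\tfrac5{72}+\tfrac7{36}p
 \le\tfrac13<\tfrac{19}{51}.
\]
For $1\le p\le\frac54$, it follows from
\[
 \tfrac1{12}(1-\lambda)+\tfrac{25}{288}\lambda+\tfrac5{162}
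 +\tfrac{35}{144}<0.361<\tfrac{19}{51}.
\]

\step{Step 4: the region $u^2>\mu$.}
By symmetry let $u>u_0:=\sqrt\mu$. Set $F(r,u):=F(r,u_0)$ and
$G(r,u):=G(r,u_0)$. With all derivatives on the right evaluated at $u_0$
from below,
\[
 \rem(r,u,t)=\rem(r,u_0,t)+\frac12(F_u-tG_u)^2+\frac14(u^2-\mu)^2
 +(u-u_0)\Bigl(F_r-\frac{t\Gamma_r}r\Bigr).
\]
Since $\frac14(u^2-\mu)^2>\mu(u-u_0)^2$,
\begin{equation}\label{eq:trunc}
 \rem(r,u,t)>\rem(r,u_0,t)
 -\frac1{4\mu}\Bigl(F_r-\frac{t\Gamma_r}r\Bigr)_-^2 .
\end{equation}
We check that the right side is nonnegative.

For $r>R$ we have $F_r\ge0$, and
$\Gamma_r^2/(4\mu)\le\frac5{72}R\delta(\Gamma_r/\delta)^2$ by
Lemma~\ref{lem:key}. This is the term reserved in \eqref{eq:goalext}.

For $r\le R$, the term subtracted in \eqref{eq:trunc} is at most
\[
 \frac3{2\mu}(F_r)_-^2+\frac3{10\mu}\,\frac{\Gamma_r^2t^2}{r^2}.
\]
By Lemma~\ref{lem:key},
$\frac3{10\mu}\Gamma_r^2\le\frac1{12}r\delta(\Gamma_r/\delta)^2$, which is
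the term reserved in \eqref{eq:goal}. If $\omega\ge0$, then
$F_r=u_0f(\tau-\theta D_1/3)\ge0$. If $\omega<0$, then $K=0$, so all of $H$
is available. In that case \eqref{eq:Fr} and
$\beta'\le\min\{\frac12,12c\}$ give
\[
 \frac3{2\mu}(F_r)_-^2\le\frac16\beta'^2(\mu-y)^2\le H .
\]
Hence $\rem>0$ for $u^2>\mu$.

Property (1) is clear from the formulas, since $\Gamma=O(r^4)$ and
$\Gamma_r=O(r^3)$ near $r=0$. Finally, $G>0$ because $G_r>0$ and
$G(0,u)=0$.
\end{proof}

\section{The defect identity, rigidity, and proofs of the theorems}

\subsection{The global comparison}
In this subsection and the next, $U$ is a regular minimizer and $F,G$ are
given by Proposition~\ref{prop:calibration}. We consider pairs on $\R^d$
such that
\begin{equation}\label{eq:pair}
 u\in H^1_{\rm loc}\cap L^4_{\rm loc},\qquad b\in H^1_{\rm loc},\qquad
 \nabla b\text{ is symmetric},\qquad\dv b=u .
\end{equation}
Since $\Delta b=\nabla u$, we have $b\in H^2_{\rm loc}$.

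\begin{proposition}\label{prop:defect}
The field $\mathbf X$ in \eqref{eq:X} belongs to $W^{1,1}_{\rm loc}$.
Almost everywhere on $\{b=0\}$ we have $\defect=-\sigma>0$. Almost
everywhere on $\{b\ne0\}$,
\begin{multline}\label{eq:defect}
 \defect=\rem(r,u,t)+\frac12(\partial_nu+F_u-tG_u)^2
 +\frac12|\nabla_\top u+G_u\mathbf m|^2\\
 +\Bigl(G_r+\frac Gr-\frac12G_u^2\Bigr)|\mathbf m|^2+\frac Gr|M_\top|^2 .
\end{multline}
Here $\nabla_\top u$ and $\mathbf m$ are the projections of $\nabla u$ and
$Mn$ onto $n^\perp$, and $M_\top$ is the block of $M$ on $n^\perp$. In
particular $\defect\ge0$, and for $u\in\mathcal A(\T_L^d)$,
\begin{equation}\label{eq:comparison}
 \E_\mu(u;\T_L^d)-\sigma L^d=\int_{\T_L^d}\defect\dd x\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:calibration}(1), $Fn\in W^{1,1}_{\rm loc}$ and
$Gn\in H^1_{\rm loc}$. The symmetric matrix field $uI-M$ lies in
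$H^1_{\rm loc}$ and is divergence free. Hence
$\mathbf X\in W^{1,1}_{\rm loc}$ and
\[
 \dv\mathbf X=\dv(Fn)-(uI-M):\nabla(Gn).
\]
Almost everywhere on $\{b=0\}$, the functions $M$, $u$, $\nabla u$, and
$\dv\mathbf X$ vanish. Elsewhere $\nabla r=Mn=(u-t)n+\mathbf m$ and
$r\nabla n=M-n\otimes Mn$. Therefore
\begin{align*}
 \dv(Fn)&=F_r(u-t)+F_u\partial_nu+\frac Frt,\\
 (uI-M):\nabla(Gn)&=G_r\bigl((u-t)t-|\mathbf m|^2\bigr)
 +G_u(t\,\partial_nu-\nabla_\top u\cdot\mathbf m)\\
 &\quad+\frac Gr\bigl(ut-|\mathbf m|^2-|M_\top|^2\bigr).
\end{align*}
Completing the squares in $\partial_nu$ and $\nabla_\top u$ gives
\eqref{eq:defect}.
\end{proof}

\subsection{Rigidity of zero defect}

\begin{lemma}\label{lem:rigidity}
If $(u,b)$ satisfies \eqref{eq:pair} and $\defect=0$ almost everywhere in
$\R^d$, then $u(x)=U(x\cdot\nu+\varphi)$ for some unit vector $\nu$ and
some $\varphi\in\R$.
\end{lemma}

\begin{proof}
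By Propositions~\ref{prop:calibration} and~\ref{prop:defect}, almost
everywhere
\[
 0<r\le R,\qquad u^2=y(r),\qquad\nabla b=u\,n\otimes n,\qquad
 \nabla u=-q(r)n .
\]
Thus $u$ and $b$ are Lipschitz, and $u^2=y(|b|)$ everywhere. On the open
set $\{b\ne0\}$ we have $\nabla n=0$ and $\nabla r=un$. On each of its
components, $n$ is therefore a constant $\nu$, and $(r,u)$ locally solves
$r_x=u$, $u_x=-q(r)$ in the variable $x\cdot\nu$. The pair $(V,U)$ solves
the same system on $[0,2\ell]$ and traces the curve $u^2=y(r)$. By
uniqueness along segments, the component is a full slab
$\{0<x\cdot\nu+\varphi<2\ell\}$, on which $u=U(x\cdot\nu+\varphi)$.

Disjoint slabs are parallel. They have equal width and cover almost all of
$\R^d$, so consecutive slabs are adjacent. On a common face
$u=\pm U(0)\ne0$. Continuity of $u$ forces the orientations to alternate,
and the conclusion follows from the symmetries of $U$.
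\end{proof}

\subsection{Proof of the periodic theorem}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Let $\mathcal I$ be the set of $\mu>2$ for which \eqref{eq:cell} has a
regular minimizer $U$. For $\mu\in\mathcal I$ there is no other minimizer.
Indeed, the periodic extension of any minimizer gives equality in
\eqref{eq:comparison} with $d=1$. By Lemma~\ref{lem:rigidity} it is a
translate of $U$, and comparing signs shows that it equals $U$.

The set $\mathcal I$ is nonempty by Lemma~\ref{lem:onset}. It is open:
by uniqueness and Lemma~\ref{lem:cell}, minimizers for nearby parameters
converge smoothly to $U$, so they are regular. It is closed in
$(2,\infty)$: a limit of regular minimizers is weakly regular, hence
regular by Proposition~\ref{prop:strict}. Therefore
$\mathcal I=(2,\infty)$.

The lower bound is now \eqref{eq:comparison}, and equality implies
\eqref{eq:lamella} by Lemma~\ref{lem:rigidity}. The minimal period of
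$U_\mu$ is $4\ell=2h_*$, so \eqref{eq:lamella} is $L$-periodic exactly when
$L\nu\in2h_*\Z^d$. Conversely, such a function has zero mean, field
$b=V(x\cdot\nu+\varphi)\nu$, and energy $\sigma L^d$.
\end{proof}

\subsection{Proof of the Neumann theorem}

\begin{proof}[Proof of Theorem~\ref{thm:neu}]
We use even reflection, as in \cite[Section~6]{Reg26}. It maps
$\mathcal A((0,L)^d)$ into $\mathcal A(\T_{2L}^d)$. It also maps the
Neumann potential to the periodic one, and so it multiplies the energy by
$2^d$. Theorem~\ref{thm:per} gives the lower bound. Equality holds exactly
when the reflected function has the form \eqref{eq:lamella} with
$2L\nu\in2h_*\Z^d$. A function \eqref{eq:lamella} is even in each
coordinate if and only if $\nu$ is parallel to a coordinate axis and
$\varphi\in h_*\Z$. This gives the stated class.
\end{proof}

\subsection{Proof of the large-volume theorem}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
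For large $L$ choose $\lambda=1+O(1/L)$ with $\lambda L\in2h_*\Z$. The
function $U_\mu(\lambda x_1)$ is admissible for both boundary conditions.
Since $\fint U_x^2=\fint V^2$, its energy density is
\[
 \sigma+\frac12(\lambda-\lambda^{-1})^2\fint U_x^2=\sigma+O(L^{-2}).
\]

For the second assertion, reflection reduces us to the torus. The average
of the defect $\defect_L$ of $u_L$ tends to zero by
\eqref{eq:comparison}. Since $\int|\nabla b_L|^2=\int u_L^2$, the average
of
\[
 I_L:=|\nabla u_L|^2+u_L^4+|b_L|^2+|\nabla b_L|^2
\]
is bounded. Suppose that along a sequence the points $x_0$ in the statement
occupy a fixed positive fraction of the torus. By Chebyshev's inequality we
can choose one of them, and translate it to the origin, so that
\[
 \int_{\R^d}\mathrm e^{-|x|}I_L\dd x\le C,\qquad
 \int_{\R^d}\mathrm e^{-|x|}\defect_L\dd x\to0 .
\]
A subsequence of $(u_L,b_L)$ converges weakly in $H^1_{\rm loc}$ to a pair
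$(u,b)$ satisfying \eqref{eq:pair}. The fields $Fn$ and $Gn$ converge
strongly in $L^2_{\rm loc}$, so $\mathbf X_L\to\mathbf X$ in distributions.
The energy is lower semicontinuous. Hence, for
$0\le\phi\in C_c^\infty(\R^d)$,
\[
 0\le\int\phi\,\defect
 =\int\bigl(\phi\,(e-\sigma)-\nabla\phi\cdot\mathbf X\bigr)
 \le\liminf_{L\to\infty}\int\phi\,\defect_L=0 .
\]
By Lemma~\ref{lem:rigidity}, $u$ has the form \eqref{eq:lamella}. Since
$u_L\to u$ in $L^2_{\rm loc}$, this contradicts the choice of the origin.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM20}
V.~Agostiniani and L.~Mazzieri,
\emph{Monotonicity formulas in potential theory},
Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No.~6.

\bibitem{ACO09}
G.~Alberti, R.~Choksi, and F.~Otto,
\emph{Uniform energy distribution for an isoperimetric problem with
long-range interactions},
J. Amer. Math. Soc. \textbf{22} (2009), 569--605.

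\bibitem{BW19}
J.~B.~van den Berg and J.~F.~Williams,
\emph{Optimal periodic structures with general space group symmetries in
the Ohta--Kawasaki problem}, arXiv:1912.00059.

\bibitem{CO05}
X.~Chen and Y.~Oshita,
\emph{Periodicity and uniqueness of global minimizers of an energy
functional containing a long-range interaction},
SIAM J. Math. Anal. \textbf{37} (2005), 1299--1332.

\bibitem{CG26}
O.~Chodosh and M.~Gianocca,
\emph{No compromise in the liquid drop model}, arXiv:2608.11517.

\bibitem{CMW11}
R.~Choksi, M.~Maras, and J.~F.~Williams,
\emph{2D phase diagram for minimizers of a Cahn--Hilliard functional with
long-range interactions},
SIAM J. Appl. Dyn. Syst. \textbf{10} (2011), 1344--1362.

\bibitem{CPW09}
R.~Choksi, M.~A.~Peletier, and J.~F.~Williams,
\emph{On the phase diagram for microphase separation of diblock copolymers:
an approach via a nonlocal Cahn--Hilliard functional},
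SIAM J. Appl. Math. \textbf{69} (2009), 1712--1738.

\bibitem{DKR22}
S.~Daneri, A.~Kerschbaum, and E.~Runa,
\emph{One-dimensionality of the minimizers for a diffuse interface
generalized antiferromagnetic model in general dimension},
J. Funct. Anal. \textbf{283} (2022), 109715.

\bibitem{DR21}
S.~Daneri and E.~Runa,
\emph{One-dimensionality of the minimizers in the large volume limit for a
diffuse interface attractive/repulsive model in general dimension},
arXiv:2104.01676.

\bibitem{DR24}
S.~Daneri and E.~Runa,
\emph{A rigorous approach to pattern formation for isotropic isoperimetric
problems with competing nonlocal interactions}, arXiv:2406.13773.

\bibitem{DMSS26}
G.~Di Fratta, C.~B.~Muratov, T.~M.~Simon, and V.~V.~Slastikov,
\emph{Uniqueness and radial symmetry of magnetic skyrmions},
arXiv:2611.02141.

\bibitem{GLL09}
A.~Giuliani, J.~L.~Lebowitz, and E.~H.~Lieb,
\emph{Periodic minimizers in 1D local mean field theory},
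Comm. Math. Phys. \textbf{286} (2009), 163--177.

\bibitem{JK00}
W.~Jin and R.~V.~Kohn,
\emph{Singular perturbation and the energy of folds},
J. Nonlinear Sci. \textbf{10} (2000), 355--390.

\bibitem{KMN20}
H.~Kn\"upfer, C.~B.~Muratov, and M.~Novaga,
\emph{Emergence of nontrivial minimizers for the three-dimensional
Ohta--Kawasaki energy}, Pure Appl. Anal. \textbf{2} (2020), 1--21.

\bibitem{MS14}
M.~Morini and P.~Sternberg,
\emph{Cascade of minimizers for a nonlocal isoperimetric problem in thin
domains}, SIAM J. Math. Anal. \textbf{46} (2014), 2033--2051.

\bibitem{Mu93}
S.~M\"uller,
\emph{Singular perturbations as a selection criterion for periodic
minimizing sequences},
Calc. Var. Partial Differential Equations \textbf{1} (1993), 169--204.

\bibitem{MuS26}
C.~B.~Muratov and T.~M.~Simon,
\emph{Wigner crystallization in the plane}, arXiv:2612.00414.

\bibitem{OK86}
T.~Ohta and K.~Kawasaki,
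\emph{Equilibrium morphology of block copolymer melts},
Macromolecules \textbf{19} (1986), 2621--2632.

\bibitem{Reg26}
D.~Reggiani,
\emph{Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa
energies}, arXiv:2610.08485.

\bibitem{Rei77}
R.~C.~Reilly,
\emph{Applications of the Hessian operator in a Riemannian manifold},
Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

\bibitem{RW03}
X.~Ren and J.~Wei,
\emph{On energy minimizers of the diblock copolymer problem},
Interfaces Free Bound. \textbf{5} (2003), 193--238.

\bibitem{Spa09}
E.~N.~Spadaro,
\emph{Uniform energy and density distribution: diblock copolymers'
functional}, Interfaces Free Bound. \textbf{11} (2009), 447--474.

\bibitem{ST11}
P.~Sternberg and I.~Topaloglu,
\emph{On the global minimizers of a nonlocal isoperimetric problem in two
dimensions}, Interfaces Free Bound. \textbf{13} (2011), 155--169.

\end{thebibliography}
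\end{document}
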